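\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\CH}{\mathbb{C}\mathrm{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\hh}{\hat h}
\newcommand{\hk}{\hat k}

\begin{document}

\title[Sharp volume comparison on K\"ahler manifolds]{Sharp Volume Comparison
on K\"ahler Manifolds with a Negative Lower Ricci Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a geodesic ball of any radius in a complete K\"ahler manifold,
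with Ricci curvature at least that of the complex hyperbolic space, has at most
the volume of the complex hyperbolic ball of the same radius. Equality holds
only if the two balls are holomorphically isometric.
\end{abstract}

\maketitle

\section{Introduction}\label{in}
Let $(M,g)$ be a complete K\"ahler manifold of complex dimension $m\ge2$ with
\begin{equation}\label{ric}
\Ric\,\ge\,-2(m+1)\,g.
\end{equation}
Equality holds in (\ref{ric}) for the complex hyperbolic space $\CH^m$ of
holomorphic sectional curvature $-4$. Bishop's theorem \cite{bishop} bounds the
volumes of balls in $(M,g)$ by those in a \emph{real} hyperbolic space. As the
latter is not K\"ahler, this bound is not sharp, and one is led to ask whether
the real hyperbolic space may be replaced by $\CH^m$.

The answer is known to be affirmative under stronger hypotheses. Li and Wang
\cite{li-wang} assume a lower bound on the bisectional curvature, and Ni and
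Zheng \cite{ni-zheng} assume separate lower bounds on the holomorphic sectional
and orthogonal Ricci curvatures. Under a Ricci bound alone, Liu
\cite{liu-local} proved the sharp comparison for real-analytic metrics and
radii that are sufficiently small, depending on the metric. He also showed that
the pointwise Laplacian comparison, on which Bishop's argument rests, is false
for complex space forms as models. For large balls he obtained nonsharp
improvements of the Riemannian estimates \cite{liu-global}. Two related sharp
results are Munteanu's upper bound for the bottom of the spectrum under
(\ref{ric}) \cite{munteanu}, and Zhang's upper bound for the total volume under
a positive lower Ricci bound \cite{zhang}.

We answer the above question in the affirmative, for all dimensions and all
radii. By Theorem~\ref{main}, condition (\ref{ric}) implies that every ball of
radius $R$ has volume at most $(\pi^m/m!)\sinh^{2m}\!R$, with equality only for
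complex hyperbolic balls.

Our model (Example~\ref{hyp}) fits into Derdzinski's study \cite{derdzinski} of Killing
potentials with geodesic gradients. There the Hessian of the potential is split
along the complex line spanned by the gradient and its orthogonal complement,
and the Bochner identity turns into ordinary differential equations for the two
eigenvalues. For an arbitrary function a similar splitting and the Bochner identity
give two divergence formulae (Section~\ref{df}). We combine them, using weights
that vary with the function and with the length of its gradient, into a
pointwise inequality (Sections~\ref{wf} and~\ref{pi}). The inequality is then
applied to a substitute for the distance function, which solves a quasilinear
Dirichlet problem (Section~\ref{dp}).

Integration by parts as a means of exploiting the K\"ahler condition under
(\ref{ric}) comes from \cite{munteanu} and \cite{liu-global}. Solutions of
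elliptic equations replace the distance function in many comparison arguments;
see, for instance, \cite{colding}. The function $F$ of Section~\ref{pi} is
analogous to the transport density of Evans and Gangbo \cite{evans-gangbo}.

\section{Preliminaries}\label{pr}
Manifolds are connected, and metrics are smooth. We write
$\langle\,,\rangle$ for $g$, and $d_v$ for the derivative in the direction of a
vector $v$. A point $o\in M$ being fixed, $r$ denotes the distance from $o$,
and $B_t=\{r<t\}$. The Bochner identity for a vector field $v$ will be used in
the form
\begin{equation}\label{bch}
\dv\,[\nabla_{\!v}v-(\dv v)v]\,=\,\Ric(v,v)+\tr\,(\nabla v)^2-(\dv v)^2.
\end{equation}

\begin{remark}\label{lapl}
Under (\ref{ric}), the Riemannian Laplacian comparison theorem gives
$\Delta s\le(2m-1)/s+2m+1$ for the distance $s$ from any point $x$, wherever
$s$ is smooth. In maximum-principle arguments a cut point $x'$ is handled by
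Calabi's device \cite{calabi}: one replaces $s$ with the upper support function
$\eta+\operatorname{dist}(x_\eta,\,\cdot\,)$, where $x_\eta$ lies at a small
distance $\eta$ from $x$ on a minimizing geodesic joining $x$ to $x'$.
\end{remark}

\begin{remark}\label{holder}
Besides linear elliptic theory we need the following estimate of
Ladyzhenskaya and Ural'tseva \cite[Theorem 13.7]{gilbarg-trudinger}. Let
$\vf$ be a $C^2$ solution, with constant boundary values, of a uniformly
elliptic equation $a^{jk}(x,\nabla\vf)\nabla_j\nabla_k\vf=u(x,\vf,\nabla\vf)$
on a compact manifold with smooth boundary, where $a^{jk}$ are smooth and $u$
is continuous. Then bounds on $|\vf|$, $|\nabla\vf|$ and $|u|$ imply a bound on
the $C^{1,\beta}$ norm of $\vf$, for some $\beta\in(0,1)$ determined by these
data.
\end{remark}

\section{The Model Space and a Comparison Theorem}\label{ms}
Throughout the paper we use the following functions of a variable $t>0$:
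\begin{equation}\label{mod}
\begin{gathered}
c=\coth t,\qquad\kappa=\tanh t,\qquad\rho=\sinh^{2m-1}\!t\,\cosh t,\\
h_0=\rho'/\rho=(2m-1)c+\kappa,\qquad k_0=c+\kappa,\qquad
V=\frac{\sinh^{2m}t}{2m}.
\end{gathered}
\end{equation}
Thus $V'=\rho$, and direct differentiation shows that
\begin{equation}\label{ode}
\begin{aligned}
h_0'+k_0^2+2(m-1)c^2&=2(m+1),\\
k_0'+h_0k_0-2(m-1)c^2&=2(m+1).
\end{aligned}
\end{equation}
Also, $h_0'\le k_0'=-(c-\kappa)^2<0$ and $|h_0'|\le2mc^2$.

\begin{example}\label{hyp}
On $\CH^m$ the function $\tau=\sinh^2r$ is a Killing potential with a geodesic
gradient, in the sense of \cite{derdzinski}: the field $J\nabla\tau$ is Killing,
and $|\nabla\tau|^2=4\tau(1+\tau)$ is a function of $\tau$. The sphere $r=t$
has the principal curvature $k_0$ in the direction of $J\nabla r$, and $c$ in
the directions orthogonal to it, so that its mean curvature is $h_0$. Equations
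(\ref{ode}) are a form of the differential equations for the two eigenvalues of
$\nabla d\tau$, cf.\ \cite[Sections 3 and 8]{derdzinski}. A ball of radius $R$
has the volume
\[
v(R)\,=\,\Vol(S^{2m-1})\,V(R)\,=\,\frac{\pi^m}{m!}\,\sinh^{2m}\!R.
\]
\end{example}

\begin{theorem}\label{main}
Let $(M,g)$ be a complete K\"ahler manifold of complex dimension $m\ge2$ with
$\Ric\ge-2(m+1)g$. Then, for every $o\in M$ and every $R>0$, the ball $B_R$ of
radius $R$ centered at $o$ satisfies the inequality
\begin{equation}\label{vol}
\Vol B_R\,\le\,\frac{\pi^m}{m!}\,\sinh^{2m}\!R.
\end{equation}
Equality holds if and only if $B_R$ is holomorphically isometric to a ball of
radius $R$ in $\CH^m$.
\end{theorem}

The inequality is proved in Section~\ref{pf}, and the equality clause in
Section~\ref{sp}.

\begin{remark}
By rescaling, Theorem~\ref{main} covers all negative lower Ricci bounds. We
make no claim about positive lower bounds, or about monotonicity of
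$\Vol B_R/v(R)$ in $R$.
\end{remark}

\section{Two Divergence Formulae}\label{df}
From now on $(M,g)$, $o$ and $R$ are as in Theorem~\ref{main}. Let $\vf>0$ be a
smooth function without critical points on an open subset of $M$. Functions of
$t$ are regarded as functions on that set, via $t=\vf$. We put
\[
w=|\nabla\vf|,\qquad\nu=w^{-1}\nabla\vf,\qquad\xi=J\nu,\qquad
S=w^{-1}\nabla d\vf,
\]
and treat $S$ as a self-adjoint endomorphism. With
$\mathcal H=\operatorname{Span}(\nu,\xi)^\perp$, let us write
\[
S\nu=\sigma\nu+e\xi+p,\qquad S\xi=e\nu+k\xi+q,\qquad\text{where }\,
p,q\in\mathcal H.
\]
The block of $S$ acting from $\mathcal H$ to $\mathcal H$ equals $S^++S^-$,
where $S^+$ commutes and $S^-$ anticommutes with $J$. Then
\begin{equation}\label{grw}
\nabla\log w=\sigma\nu+e\xi+p,\qquad\nabla_{\!\nu}\nu=e\xi+p,\qquad
h:=\dv\nu=k+\tr S^+.
\end{equation}
The deviation from Example~\ref{hyp} is measured by
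\[
\hh=h-h_0,\quad\hk=k-k_0,\quad N=S^+-c\,\mathrm{Id},\quad
\mathcal R=\Ric(\nu,\nu)+2(m+1)\ge0.
\]

\begin{lemma}\label{twodv}
The vector fields $Y=e\xi+p-\hh\nu$ and $Y^*=e\xi+Jq-\hk\nu$ satisfy
\begin{align}
\dv Y&=\mathcal R+|N|^2+|S^-|^2+2|q|^2+\hk^2-\hh^2\label{dvy}\\
&\qquad+2\kappa\hk+(2c-h_0)\hh+(w-1)h_0',\notag\\
\dv Y^*&=\mathcal R-|N|^2+|S^-|^2+2\langle p,Jq\rangle\label{dvs}\\
&\qquad+2c\hk-(c-\kappa)\hh+(w-1)k_0'.\notag
\end{align}
\end{lemma}

\begin{proof}
For $v=\nu$, identity (\ref{bch}) reads
\begin{equation}\label{one}
\dv\,(e\xi+p-h\nu)=\Ric(\nu,\nu)+k^2+2|q|^2+|S^+|^2+|S^-|^2-h^2.
\end{equation}
For $v=J\nabla\vf$ we have $\nabla v=wJS$, since $\nabla J=0$. Hence
$\dv v=0$ and $\nabla_{\!v}v=w^2(e\xi+Jq-k\nu)$. In an orthonormal frame,
\begin{align*}
\tr\,(JS)^2&=-\sum_{j,l}\langle Se_j,e_l\rangle\langle SJe_j,Je_l\rangle\\
&=-2\sigma k+2e^2+4\langle p,Jq\rangle-|S^+|^2+|S^-|^2.
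\end{align*}
As $\Ric(\xi,\xi)=\Ric(\nu,\nu)$, relations (\ref{bch}) and (\ref{grw}) now
give
\begin{equation}\label{two}
\dv\,(e\xi+Jq-k\nu)=\Ric(\nu,\nu)-|S^+|^2+|S^-|^2+2\langle p,Jq\rangle.
\end{equation}
We add $\dv(h_0\nu)=h_0h+wh_0'$ to (\ref{one}), and $\dv(k_0\nu)=k_0h+wk_0'$
to (\ref{two}). The assertion then follows from (\ref{ode}) and the equality
$|S^+|^2=2(m-1)c^2+2c(\hh-\hk)+|N|^2$.
\end{proof}

\section{Three Weight Functions}\label{wf}
Let $\Omega,A,C:(0,R]\to\bbR$ be the solution, vanishing at $t=R$, of the
linear system
\begin{equation}\label{sys}
\begin{gathered}
\Omega'=-1-h_0\Omega,\qquad A'=(2c-h_0)A+(c-\kappa)C-\Omega,\\
C'=2cC-2\kappa A.
\end{gathered}
\end{equation}
The system is chosen so that, when $w=1$, the divergence of
$AY-CY^*-\Omega\nu$ has the constant term $1$ and no terms linear in $\hh$ or
$\hk$. Note that
\begin{equation}\label{rom}
\rho\,\Omega=V(R)-V.
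\end{equation}
Thus $\Omega$ is positive and decreasing on $(0,R)$. On that interval we set
\begin{equation}\label{abb}
\begin{gathered}
\alpha=A/\Omega,\qquad\theta=C/A,\qquad\gamma=A/\Omega^2,\qquad b=1-\gamma,\\
a=(1+c)\alpha,\qquad\lambda=\kappa\alpha,\qquad
\mu=(c-\kappa)C/\Omega=(1-\kappa)\theta a.
\end{gathered}
\end{equation}

\begin{lemma}\label{wghts}
On $(0,R)$ one has $A>0$, and
\begin{enumerate}
\item[(i)] $0<\theta<1/(m+1)$ and $0<\gamma\le1/2\le b<1$, while $a\le b$,
\item[(ii)] $0<\mu\le(1-\kappa)a/3$ and $0<\lambda\le\kappa a/2$,
\item[(iii)] $2\mu+\mu^2+4\lambda^2<b$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $t\to R$, we have $\Omega\sim R-t$, $A\sim(R-t)^2/2$ and
$C\sim\kappa(R-t)^3/3$. So there is a maximal interval $(t_0,R)$ on which $A>0$
and $0<\theta<1/(m+1)$. We first prove the remaining claims on it. By
(\ref{sys}),
\begin{equation}\label{int}
\Big(\frac{\rho A}{\sinh^2t}\Big)'=-\frac{(1-\mu)\rho\,\Omega}{\sinh^2t},
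\qquad\Big(\frac{C}{\sinh^2t}\Big)'=-\frac{2\kappa A}{\sinh^2t}.
\end{equation}
Let $u=\rho\,\Omega$, so that $u'=-\rho$. Since $\mu>0$, (\ref{int}) gives
\[
\rho A\,\le\,I:=\sinh^2t\int_t^R\frac{u(s)}{\sinh^2s}\,ds.
\]
As $\rho$ is increasing, $I\le\int_t^Ru\,ds\le u^2/(2\rho)$. Hence
$\gamma\le1/2$. Next, integration by parts and the identity
$(c^2-1)\sinh^2t=1$ yield
\[
(1+c)I\,=\,u-(1+c)\sinh^2t\int_t^R\frac{\rho(s)\,ds}{(1+\coth s)\sinh^2s}
\,\le\,u-\frac I\Omega,
\]
because $\coth s\le c$ and $\rho(s)=u(s)/\Omega(s)\ge u(s)/\Omega(t)$ for
$s\ge t$. Therefore $(1+c+1/\Omega)A\le\Omega$, that is, $a\le b$.

Now (ii) follows, since $\theta<1/3$ and $\lambda=a\kappa^2/(1+\kappa)$. In
turn, (ii) gives $2\mu+\mu^2+4\lambda^2\le\frac79(1-\kappa)a+\kappa a<a$,
which proves (iii).

Suppose that $t_0>0$. As $\mu\le1/3$, (\ref{int}) shows that $A$ and $C$ are
positive at $t_0$. Thus $\theta(t_0)=1/(m+1)$ and $\theta'(t_0)\le0$. However,
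$1/\alpha\ge1+c$, and so at $t_0$, by (\ref{sys}),
\[
\theta'=\theta\,[h_0+1/\alpha-(c-\kappa)\theta]-2\kappa
\,\ge\,\frac{(2m-1)c+2\kappa+1}{m+1}-2\kappa\,>\,0.
\]
This contradiction shows that $t_0=0$.
\end{proof}

\begin{remark}\label{extz}
The function $Z=1/\alpha$ satisfies
\begin{equation}\label{zin}
Z\ge1+c,\qquad Z'+2cZ\ge2.
\end{equation}
Indeed, $a\le1$, while (\ref{sys}) and Lemma~\ref{wghts} give
$Z'+2cZ=(b-\mu)Z^2\ge\frac23aZ^2\ge\frac23(1+c)^2$. The same equality shows that
$Z'>0$ near $R$. For any $R'<R$ close to $R$ we may therefore extend $1/\alpha$
from $(0,R']$ to a smooth function $Z$ on $(0,\infty)$ which is nondecreasing
on $[R',\infty)$. This extension again satisfies (\ref{zin}).
\end{remark}

\section{A Pointwise Inequality}\label{pi}
The term $-\hh^2$ in (\ref{dvy}) has an unfavorable sign. To offset it we let
the weights depend on $w$, through a new variable $F\ge0$. Set
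\[
f=1-F,\qquad U=\max\,(1-F^2,0),\qquad G=1-U^2.
\]
Thus $G$ is a $C^1$ function of $F$, equal to $1$ for $F\ge1$, and
\begin{equation}\label{gee}
G=(1+U)F^2,\qquad G'=4FU,\qquad U=(2-f)f\qquad\text{if }\,F\le1.
\end{equation}
By a \emph{gauge} we mean a function $\psi(F)=\exp\int_1^FE(s)\,ds/s$, where
$E$ is smooth and positive on $(0,\infty)$, equal to $1$ near $0$ and near
$\infty$, and
\begin{equation}\label{gau}
U^2/(3m)\,\le\,E\,\le\,1.
\end{equation}
A gauge is a diffeomorphism of $[0,\infty)$, linear near $0$. It satisfies
$\psi(F)\ge F$ for $F\le1$, and $1<\psi(2)\le2$.

Let $\psi_0$ be given by the same formula with $E=U^2/(3m)$. It is not a gauge,
since $\psi_0=1$ on $[1,\infty)$. As $(1+s)^2/s$ decreases on $(0,1]$,
\begin{equation}\label{def}
0\le F(1-\psi_0)\le\frac F{3m}\int_F^1\frac{(1-s^2)^2}s\,ds\le\frac{U^2f}{9m}
\qquad\text{if }\,F\le1.
\end{equation}
The number
\[
\ve(\psi)=\sup\,\{F\,|\psi(F)-\psi_0(F)|:0<F\le2\}
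\]
can be made arbitrarily small, by letting $E$ tend to $U^2/(3m)$ uniformly on
compact subsets of $(0,2]$.

Let us fix a gauge $\psi$ and a function $\vf$ as in Section~\ref{df}, with
values in $(0,R)$. We make $F$ a function on the domain of $\vf$ by requiring
that $w=\psi(F)$. In this section we assume that $F\le2$ and
\begin{equation}\label{pde}
\dv\,(F\nu)\,=\,Fh_0+(F-1)/\alpha.
\end{equation}
Our aim is to estimate the divergence of the vector field
\begin{equation}\label{dbl}
W\,=\,AF^2\,Y-CG\,Y^*-\Omega\,(2F-F^2)\,\nu.
\end{equation}
We write $y=\alpha F\hk$ and $z=-\alpha\,d_\nu F$. Then (\ref{pde}) and
(\ref{grw}) become
\begin{equation}\label{zzz}
\alpha F\hh=z-f,\qquad\nabla F=-(z/\alpha)\,\nu+(F/E)(e\xi+p).
\end{equation}
With $\zeta=1-\mu+(h_0-2c)\alpha$, we define two functions of $t,F,y,z$ by
\begin{align}
\mathcal E&=\gamma+\alpha h_0+(2c\alpha+\mu-b)f+\zeta z\label{eee}\\
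&\qquad+2(c\theta\alpha-\lambda)\frac G{F^2}\,y
+\alpha^2F\Big(h_0'-\theta\frac G{F^2}k_0'\Big),\notag\\
\Phi&=bf^2+y^2+z^2-\theta\frac{G'}F\,yz\label{phi}\\
&\qquad+\frac{G-F^2}F\,[\mu(z-f)-2\lambda y]-F(1-\psi_0)\,\mathcal E.\notag
\end{align}

\begin{lemma}\label{divw}
Under these assumptions,
$\gamma\,(\dv W-1)\ge\Phi+F(\psi-\psi_0)\,\mathcal E$.
\end{lemma}

\begin{proof}
By the Leibniz rule,
\begin{align*}
\dv W&=AF^2\dv Y-CG\dv Y^*-\Omega(2F-F^2)(h_0+\hh)\\
&\quad+w\,[-A'F^2\hh+C'G\hk-\Omega'(2F-F^2)]\\
&\quad+\langle\nabla F,\,2AF\,Y-CG'\,Y^*-2\Omega f\nu\rangle.
\end{align*}
We substitute (\ref{dvy}), (\ref{dvs}), (\ref{sys}) and the formula for
$\nabla F$. The terms involving $\mathcal R,N,S^-,e,p,q$ add up to
$A\mathcal Q$, where
\begin{align*}
\mathcal Q&=(F^2-\theta G)(\mathcal R+|S^-|^2)+(F^2+\theta G)|N|^2
+(2F^2-\theta FG')\,e^2/E\\
&\quad+2F^2|p|^2/E+2F^2|q|^2-\theta\,(2G+FG'/E)\langle p,Jq\rangle.
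\end{align*}
In the other terms we write $w=1+(w-1)$. The coefficient of $w-1$ is
\[
AF^2h_0'-CGk_0'-A'F^2\hh+C'G\hk-\Omega'(2F-F^2).
\]
Since $A'=-\zeta\Omega$, $C'=2(c\theta\alpha-\lambda)\Omega$ and
$\gamma=\alpha/\Omega$, this equals $F\mathcal E/\gamma$ by (\ref{zzz}). What
remains is
\begin{align*}
&1-f^2+AF^2(\hk^2-\hh^2)+2\kappa A(F^2-G)\hk+\Omega\,[\mu(G-F^2)-2Ff]\,\hh\\
&\qquad+(z/\alpha)(2AF\hh-CG'\hk+2\Omega f).
\end{align*}
We multiply it by $\gamma$, use (\ref{zzz}), and note that
\[
-(z-f)^2-2f(z-f)+2z(z-f)+2fz\,=\,f^2+z^2.
\]
The result is the identity
$\gamma(\dv W-1)=\gamma A\mathcal Q+\Phi+F(\psi-\psi_0)\mathcal E$.

It remains to show that $\mathcal Q\ge0$. Its first three terms are
nonnegative, as $G\le2F^2$, $FG'\le4F^2$ and $\theta<1/3$. The sum of the last
three is nonnegative provided that
\[
\theta\,(2G+FG'/E)\,\le\,4F^2/\sqrt E.
\]
For $F\ge1$ this is clear. For $F<1$, by (\ref{gee}) and
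Lemma~\ref{wghts}(i), it suffices that $\sqrt E+U/\sqrt E\le m+1$. The
left-hand side is convex in $\sqrt E$, so only the two extreme values allowed
by (\ref{gau}) need to be checked. At $E=1$ it is at most $2$. At $E=U^2/(3m)$
it is at most $(3m+1)/\sqrt{3m}$, and $(3m+1)^2\le3m(m+1)^2$ for $m\ge2$.
\end{proof}

Let us regard $\Phi$ as a polynomial in $(y,z)$. By (\ref{gee}), its
coefficients are continuous in $(t,F)\in(0,R)\times[0,2]$. Its quadratic part is
\begin{equation}\label{qdr}
y^2+z^2-2\vartheta yz,\qquad\text{with }\,0\le\vartheta=2\theta U\le2U/3.
\end{equation}
Hence $\Phi_{\min}(t,F)=\min_{y,z}\Phi$ exists and is continuous.

\begin{lemma}\label{posit}
One has $\Phi_{\min}\ge0$, and the inequality is strict if $F\ne1$.
\end{lemma}

\begin{proof}
If $F\ge1$, then $G=\psi_0=1$. Completing the squares, we get
\begin{align*}
\Phi_{\min}&=f^2\,[\,b-\mu(1+1/F)-(\lambda^2+\mu^2/4)(1+1/F)^2\,]\\
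&\ge f^2\,(b-2\mu-\mu^2-4\lambda^2),
\end{align*}
and Lemma~\ref{wghts}(iii) applies.

Now let $F<1$. We put $d=F(1-\psi_0)$ and $T=bU^2f>0$, so that
$bd\le T/(9m)$ by (\ref{def}). Lemma~\ref{wghts} gives $c\alpha\le b$,
$\gamma\le b$ and $1\le2b$, as well as
\begin{equation}\label{bds}
\begin{gathered}
\alpha h_0\le(2m-1)b,\qquad2c\alpha+\mu-b\le4b/3,\\
0\le\zeta\le(2m-1)b,\qquad|c\theta\alpha-\lambda|\le b/2.
\end{gathered}
\end{equation}
The last term of (\ref{eee}) is nonpositive, since $h_0'\le k_0'<0$ and
$\theta G\le F^2$. The constant term of $\Phi$ is therefore at least
\begin{equation}\label{cst}
bf^2-\mu FUf-bd\,\Big(2m+\frac{4f}3\Big)\,\ge\,
bf^2-\mu FUf-\Big(\frac29+\frac{2f}{27}\Big)T.
\end{equation}
The linear part of $\Phi$ is the Euclidean inner product of $(y,z)$ and
$-2(l_0+l_1)$, where
\[
l_0=FU\,(\lambda,\,-\mu/2),\qquad
l_1=d\,\big((c\theta\alpha-\lambda)(1+U),\,\zeta/2\big).
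\]
The minimum of its sum with (\ref{qdr}) equals $-\|l_0+l_1\|^2$, for the norm
given by $\|(x_1,x_2)\|^2=(x_1^2+x_2^2+2\vartheta x_1x_2)/(1-\vartheta^2)$.

The components of $l_0$ have opposite signs, and $1-\vartheta^2\ge1-U/2\ge F$.
Thus $\|l_0\|^2\le FU^2(\lambda^2+\mu^2/4)$. Since $U\le2f$ and $FU\le4/9$,
Lemma~\ref{wghts}(iii) yields
\[
\mu FUf+\|l_0\|^2\le bFUf/2,\qquad\|l_0\|\le1/3.
\]
Furthermore, $\|(x_1,x_2)\|^2\le3(x_1^2+x_2^2)$ and $1+(m-\frac12)^2\le m^2$.
So, by (\ref{bds}), $\|l_1\|\le\sqrt3\,mbd\le T/5$. As $T\le f$, these estimates
and (\ref{cst}) show that
\[
\Phi_{\min}\,\ge\,bf^2-\frac{bFUf}2
-\Big(\frac29+\frac{2f}{27}+\frac2{15}+\frac f{25}\Big)T.
\]
Finally,
\[
bf^2-\frac{bFUf}2\,=\,\frac{3-f}{2(2-f)^2}\,T\,\ge\,\Big(\frac38+\frac f4\Big)T.
\]
Hence $\Phi_{\min}\ge(\frac38-\frac{16}{45})\,T>0$.
\end{proof}

\begin{remark}\label{cntrl}
For $F\le2$, all coefficients of $\Phi$ and $\mathcal E$ are bounded in terms of
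$m$ alone, by Lemma~\ref{wghts}. In view of (\ref{qdr}) and Lemma~\ref{posit},
$y^2+z^2$ is thus at most a constant multiple of $1+\Phi$. Also, by (\ref{dbl})
and (\ref{zzz}),
\begin{equation}\label{nrm}
\begin{aligned}
\langle W,\nu\rangle&=-AF^2\hh+CG\hk-\Omega(2F-F^2)\\
&=\Omega\,(\theta Gy/F-Fz-F).
\end{aligned}
\end{equation}
Consequently, there is a constant $\Lambda$, depending only on $m$, with
\[
|\mathcal E|\le\Lambda\sqrt{1+\Phi},\qquad
|\langle W,\nu\rangle|\le\Lambda\,\Omega\sqrt{1+\Phi}.
\]
\end{remark}

\section{A Dirichlet Problem}\label{dp}
Let $L=2+10mR$. We fix a compact connected domain $D_0\supset B_{2L}$ with
smooth, possibly empty, boundary. For $\delta\in(0,1)$ less than the injectivity
radius at $o$, we set $D=D_0\smallsetminus B_\delta$.

Given a gauge $\psi$ and a smooth function $Z$ on $(0,\infty)$ satisfying
(\ref{zin}), consider the equation
\begin{equation}\label{eqz}
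\dv\,(F\nu)\,=\,Fh_0(\vf)+(F-1)Z(\vf),\qquad\text{where }\,|\nabla\vf|=\psi(F).
\end{equation}
Multiplied by $w/F$, it is the case $s_1=s_2=1$ of
\begin{equation}\label{hom}
\mathcal L\vf:=\Delta\vf+(1/E-1)\,\nabla d\vf(\nu,\nu)
\,=\,s_1w\,(h_0+Z)-s_2Zw/F.
\end{equation}
For small $w$ we have $E=1$, and $w/F$ is a positive constant. Both equations
thus make sense at critical points of $\vf$. The coefficients of $\mathcal L$
are smooth functions of $\nabla\vf$, and $\mathcal L$ is uniformly elliptic. The
right-hand side of (\ref{hom}) is locally Lipschitz in $(\vf,\nabla\vf)$, and
smooth where $\nabla\vf\ne0$.

\begin{lemma}\label{exist}
If $\delta$ is sufficiently small, and then $\ve(\psi)$ is sufficiently small,
equation {\rm(\ref{eqz})} has a solution $\vf\in C^2(D)$ such that $\vf=\delta$
on $\partial D$, while $\vf\ge\delta$ and $F<2$ on $D$.
\end{lemma}

\begin{proof}
We extend $h_0$ and $Z$ from $[\delta,\infty)$ to smooth positive functions on
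$\bbR$. Let $(s_1,s_2)$ run along the line segments from $(0,0)$ to $(1,0)$,
and from there to $(1,1)$. Let $\vf$ be a $C^2$ solution of (\ref{hom}) with
boundary value $\delta$. The term containing $s_1$ may be viewed as a linear
first-order term with bounded coefficients. So, by the maximum principle,
$\vf\ge\delta$, and $\vf=\delta$ identically if $s_2=0$.

We claim that $\max F\ne2$. Suppose that $\max F=2$. Then $s_1=1$, and the
values of $\vf$ lie in a compact subinterval of $[\delta,\infty)$ which does
not depend on $\psi$, since $w\le2$. Near a maximum point of $F$ the function
$\vf$ is smooth, and
\begin{equation}\label{lvl}
h+d_\nu\log F\,=\,h_0+(1-s_2/F)Z.
\end{equation}
Let $x=1-s_2/2\in[\frac12,1]$.

If the maximum point lies on $\partial D$, then $\nu$ is the inner normal and
$d_\nu F\le0$. Thus $h\ge h_0(\delta)+1/(2\delta)$. But $h$ is the mean
curvature of $\partial D$, which equals $h_0(\delta)+O(\delta)$ on
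$\partial B_\delta$ and is independent of $\delta$ on $\partial D_0$. This is
impossible for small $\delta$.

At an interior maximum point, $dw=0$ and $\nabla d\log w\le0$. By (\ref{grw}),
$\dv(e\xi+p)$ is then the trace of $\nabla d\log w$ over $\nu^\perp$, and so it
is nonpositive. Formula (\ref{one}) and the Schwarz inequality give
$d_\nu h\le2(m+1)-h^2/(2m-1)$. On the other hand, (\ref{lvl}) and its
derivative along $\nu$ show that $h=h_0+xZ$ and $d_\nu h\ge w(h_0'+xZ')$. Hence
\begin{equation}\label{brn}
\psi(2)\,(h_0'+xZ')+\frac{(h_0+xZ)^2}{2m-1}-2(m+1)\,\le\,0.
\end{equation}
The middle term is at least $(2m-1)c^2+2+2cxZ$, and
$h_0'=2m-(2m-1)c^2-\kappa^2$. With $\psi(2)$ replaced by $1$, the left-hand
side of (\ref{brn}) is therefore at least
$x(Z'+2cZ)-\kappa^2\ge1-\kappa^2>0$. As $|\psi(2)-1|\le\ve(\psi)$ and $t$ ranges
over a fixed compact interval, (\ref{brn}) fails when $\ve(\psi)$ is small. This
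proves our claim.

By Remark~\ref{holder}, all solutions with $F\le2$ have $C^{1,\beta}$ norms less
than some constant $K$. Let $\mathcal O\subset C^{1,\beta}(D)$ be the open set
of functions with norm less than $K$ and gradient shorter than $\psi(2)$
everywhere. Given an element of its closure, we insert it into the coefficients
and the right-hand side of (\ref{hom}), and solve the resulting linear equation
with boundary value $\delta$. By Schauder theory this defines a compact homotopy
of mappings $\overline{\mathcal O}\to C^{1,\beta}(D)$. As shown above, it has no
fixed points on $\partial\mathcal O$. At $(s_1,s_2)=(0,0)$ it is the constant
mapping with the value $\delta\in\mathcal O$. The Leray--Schauder degree thus
equals $1$, and a fixed point exists at $(1,1)$.
\end{proof}

\begin{lemma}\label{grwth}
On $D\cap\{r\le L\}$, the solution in Lemma~{\rm\ref{exist}} satisfies
\[
\frac{\sqrt{1+(r-\delta)^2}-1}{10m}\,\le\,\vf\,\le\,\delta+\psi(2)(r-\delta).
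\]
In particular, $\vf\ge R$ wherever $r=L$.
\end{lemma}

\begin{proof}
The upper bound follows by integrating $w<\psi(2)$ along minimizing geodesics
to $o$. For the lower bound, let $\delta<r(x)\le L$, and let $s$ be the distance
from $x$. The ball $\{s\le r(x)-\delta\}$ is contained in $D$. It suffices to
show that the minimum of $\vf+\sqrt{1+s^2}/(10m)$ over this ball cannot be
attained where $s<r(x)-\delta$.

At such a minimum point, $F\le w\le1/(10m)$, so that $1/E\le6m$ by (\ref{gau}).
Moreover, $\nu=-\nabla s$ unless $s=0$. The second derivative of
$\sqrt{1+s^2}$ is at most $1$, and its first derivative is at most
$\min(s,1)$. Remark~\ref{lapl} now gives
\[
\mathcal L\vf\,\ge\,-(6m+5m)/(10m)\,=\,-11/10,
\]
which also holds if $s=0$. On the other hand, $h_0\le2mZ$, $Z\ge2$ and
$w/F\ge1$. Thus (\ref{hom}) yields $\mathcal L\vf\le Z[(2m+1)w-1]\le-3/2$, a
contradiction.
\end{proof}

\begin{remark}\label{regul}
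The solution $\vf$ is smooth away from its critical set. By Hopf's lemma that
set does not meet $\partial D$. It has measure zero, since $\Delta\vf<0$ on it.
Near a critical point $\Delta\vf$ is Lipschitz, so that $\vf$ is of Sobolev
class $W^{3,2}$, and $F$ is a constant multiple of $w$. With $v=\nabla\vf$, one
has
\[
w^2Y=\nabla_{\!v}v-(\Delta\vf)v+h_0wv,\qquad w^2Y^*=\nabla_{\!Jv}Jv+k_0wv.
\]
By (\ref{gee}), the field (\ref{dbl}) therefore extends across the critical set
to a continuous vector field on $\{\vf<R\}$, locally of class $W^{1,2}$. The
divergence theorem applies to it.
\end{remark}

\section{Proof of Theorem~\ref{main}, first part}\label{pf}
Given a small $\eta>0$, we make three choices, in this order.

First, the integral of $1/\Omega$ diverges at $R$. So there are $R'<R$ and a
smooth function $\chi:\bbR\to[0,1]$ such that
\[
\chi=1\,\text{ on }\,(-\infty,R-\eta],\qquad\chi=0\,\text{ on }\,[R',\infty),
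\qquad\Omega\,|\chi'|\le\eta\,\text{ on }\,(0,R).
\]
Increasing $R'$ if necessary, we choose $Z$ as in Remark~\ref{extz}.

Secondly, on $\partial B_\delta$, with the normal $\nu=\nabla r$, the
quantities $\hh$ and $\hk$ are determined by the second fundamental form, and
they are both $O(\delta)$. By (\ref{rom}), the product of $\Omega(\delta)$ and
the area of $\partial B_\delta$ tends to $v(R)$ as $\delta\to0$. We may thus fix
$\delta<\eta$, small enough for Lemma~\ref{exist}, with
\begin{equation}\label{flx}
\int_{\partial B_\delta}\Omega(\delta)\,(1+4|\hh|+|\hk|)\,\le\,v(R)+\eta.
\end{equation}

Thirdly, we choose a gauge $\psi$ to which Lemma~\ref{exist} applies, such that
$\ve(\psi)\le\eta$ and $\Lambda\,\ve(\psi)\le\eta\gamma$ on $[\delta,R']$.

Let $\vf$ be the resulting solution, and let us write $\chi$ for $\chi(\vf)$.
Where $\vf\le R'$, equation (\ref{eqz}) coincides with (\ref{pde}). Almost
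everywhere on that set, Lemmas~\ref{divw} and~\ref{posit} and
Remark~\ref{cntrl} give
\[
\dv W\,\ge\,1+\Phi/\gamma-\eta\sqrt{1+\Phi}\,\ge\,(1-\eta)(1+\Phi).
\]
Since $w\le2$, we also have
\[
|\langle\nabla\chi^2,W\rangle|\,\le\,4\eta\Lambda\chi\sqrt{1+\Phi}
\,\le\,\eta\chi^2(1+\Phi)+4\eta\Lambda^2.
\]
By Lemma~\ref{grwth}, $\chi^2W$ vanishes near the set $r=L$. On
$\partial B_\delta$ we have $\chi=1$ and $\nu=\nabla r$. There, by the first
line of (\ref{nrm}), $-\langle W,\nu\rangle$ does not exceed the integrand in
(\ref{flx}). Integrating $\dv(\chi^2W)$ over $B_L\smallsetminus B_\delta$, as
Remark~\ref{regul} allows, we obtain
\begin{equation}\label{fin}
(1-2\eta)\int_{B_L\smallsetminus B_\delta}\chi^2\,(1+\Phi)
\,\le\,v(R)+\eta+4\eta\Lambda^2\Vol B_L.
\end{equation}
Neither $L$ nor $\Lambda$ depends on $\eta$. By the upper bound in
Lemma~\ref{grwth}, $\chi=1$ on any given compact subset of
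$B_R\smallsetminus\{o\}$ once $\eta$ is small. As $\Phi\ge0$, letting $\eta\to0$
in (\ref{fin}) proves (\ref{vol}).

\section{Proof of Theorem~\ref{main}, second part}\label{sp}
A ball isometric to one of radius $R$ in $\CH^m$ has the volume $v(R)$.
Conversely, let us assume that $\Vol B_R=v(R)$.

\begin{lemma}\label{lapr}
On $B_R\smallsetminus\{o\}$ the function $r$ is smooth, and $\Delta r=h_0(r)$.
\end{lemma}

\begin{proof}
We carry out the construction of Section~\ref{pf} for a sequence $\eta_j\to0$,
and mark the resulting objects with the subscript $j$. By (\ref{fin}) and our
assumption, $\int\chi_j^2\Phi_j\to0$. Since $w_j\le2$, a subsequence of the
$\vf_j$ converges, locally uniformly on $\{0<r\le L\}$, to a function $\vf$. By
Lemma~\ref{grwth},
\begin{equation}\label{lim}
(\sqrt{1+r^2}-1)/(10m)\,\le\,\vf\,\le\,r.
\end{equation}
The open set $M'=\{0<r<L,\ \vf<R\}$ thus contains $B_R\smallsetminus\{o\}$.

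On compact subsets of $M'$, Lemma~\ref{posit} shows that $F_j\to1$ in measure.
Hence $w_j\to1$ in measure as well. It follows that
$F_j\nu_j-\nabla\vf_j\to0$ in $L^2_{\mathrm{loc}}(M')$, and so $F_j\nu_j$
converges weakly to $\nabla\vf$. In the limit, (\ref{pde}) becomes
$\Delta\vf=h_0(\vf)$. In particular, $\vf$ is smooth on $M'$.

Next, for a smooth function $u$ with compact support in $M'$,
\[
\int uF_jw_j\,=\,-\int\vf_j\langle F_j\nu_j,\nabla u\rangle
-\int u\,\vf_j\dv(F_j\nu_j).
\]
By (\ref{pde}), the right-hand side tends to
\[
-\int\vf\langle\nabla\vf,\nabla u\rangle-\int u\,\vf\Delta\vf
\,=\,\int u\,|\nabla\vf|^2,
\]
while the left-hand side tends to $\int u$. Thus $|\nabla\vf|=1$ on $M'$. In view
of (\ref{lim}), the integral curve of $-\nabla\vf$ starting at $x\in M'$ stays
in $M'$ until it reaches $o$, and its length is $\vf(x)$. Therefore $r\le\vf$
on $M'$, and $\vf=r$ there by (\ref{lim}).
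\end{proof}

\begin{lemma}\label{hess}
On $B_R\smallsetminus\{o\}$ the Hessian of $r$ acts as $k_0(r)$ on $J\nabla r$,
and as $\coth r$ on the vectors orthogonal to $\nabla r$ and $J\nabla r$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{twodv} to $\vf=r$. Here $w=1$, while $e$, $p$ and $\hh$
vanish. So $Y=0$, and (\ref{dvy}) reads
\begin{equation}\label{rig}
-2\kappa\hk\,=\,\mathcal R+|N|^2+|S^-|^2+2|q|^2+\hk^2.
\end{equation}
Thus $\hk\le0$. By (\ref{dvs}) and (\ref{rig}),
$\dv Y^*\le2(c-\kappa)\hk\le0$. Since $Y^*=Jq-\hk\nu$ is bounded near $o$,
integration over $B_t$ gives $\int_{\partial B_t}\hk\ge0$ for every $t<R$.
Hence $\hk=0$, and (\ref{rig}) shows that $N$, $S^-$ and $q$ vanish.
\end{proof}

By Lemma~\ref{lapr}, the unit-speed geodesics issuing from $o$ are integral
curves of $\nabla r$ for $0<t<R$. They are therefore minimizing, and $\exp_o$
maps the open ball of radius $R$ in $T_oM$ diffeomorphically onto $B_R$. Along
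each of these geodesics the two eigenspaces in Lemma~\ref{hess} are parallel. A
normal Jacobi field $X$ vanishing at $o$ satisfies
$\nabla_{\!\nu}X=\nabla_{\!X}\nabla r$. Its two components are thus parallel
fields multiplied by $\sinh t\cosh t$ and by $\sinh t$, just as in $\CH^m$.

Consequently, a complex-linear isometry of $T_oM$ onto a tangent space of
$\CH^m$ induces, through the exponential mappings, an isometry of $B_R$ onto a
ball of radius $R$ in $\CH^m$. This isometry is holomorphic, since both complex
structures are parallel and they correspond to each other at the center. The
proof of Theorem~\ref{main} is complete.

\end{document}
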